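\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\ep}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Wcs}{\mathcal{W}^{cs}}
\newcommand{\Wcu}{\mathcal{W}^{cu}}

\title{The $C^1$ Palis Density Conjecture\\ and Lipschitz Periodic Shadowing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a diffeomorphism of a closed manifold of any dimension
can be $C^1$-approximated by a hyperbolic diffeomorphism or by one
with a homoclinic tangency or a heterodimensional cycle. This is the
density conjecture of Palis in the $C^1$ topology. Thus, away from
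these two bifurcations, Lipschitz periodic shadowing holds on an
open and dense set.
\end{abstract}

{\bf Keywords:} Palis conjecture; hyperbolicity; shadowing;
$\Omega$-stability; heterodimensional cycle

{\bf AMS(MOS) subject classifications.} 37C20, 37C50, 37D20, 37D30

\section{Introduction}

For smooth systems, quantitative shadowing is a form of stability.
A diffeomorphism has Lipschitz shadowing exactly when it is
structurally stable \cite{PT}, and Lipschitz periodic shadowing
exactly when it is $\Omega$-stable \cite{OPT}. Palmer, Pilyugin and
Tikhomirov \cite{PPT} proved both equivalences for flows. Robust
shadowing also forces structural stability of a diffeomorphism
\cite{Sak}. Abdenur and D\'{\i}az \cite{AD} conjectured that, for a
$C^1$-generic diffeomorphism, shadowing alone forces hyperbolicity,
and proved this when there are finitely many homoclinic classes.

These results identify the systems with good shadowing, but do not
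explain why such systems fail to be dense. Two simple obstructions
are known, homoclinic tangencies and heterodimensional cycles. Palis
\cite{Pal} conjectured that every diffeomorphism can be approximated
by one that is hyperbolic or has one of these two obstructions.

In the $C^1$ topology the conjecture was proved for surfaces by
Pujals and Sambarino \cite{PS}. A version for three-dimensional
vector fields is due to Crovisier and Yang \cite{CY}. For generic
diffeomorphisms far from both bifurcations, Wen \cite{Wen} showed
that minimally nonhyperbolic sets are partially hyperbolic, and
Crovisier \cite{Cr} extended this to all chain recurrence classes.
Crovisier and Pujals \cite{CP}, developing work of Pujals \cite{Pu},
showed that there are finitely many attractors, that they are
hyperbolic, and that the union of their basins is dense. This leaves
the classes of saddle type: homoclinic classes with one or two weak
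central directions, and classes without periodic points.

We treat both kinds and so prove the $C^1$ conjecture in every
dimension. For homoclinic classes we start, as in \cite{CP}, from two
points on one strong stable leaf. The difficulty is to move one orbit
onto the strong stable leaf of another without disturbing the second.
We overcome it by choosing the two orbits to have the shortest
possible pasts, and by a dichotomy for returns which controls their
common future. Classes without periodic points are removed all at
once by inserting attracting and repelling layers in the central
direction. The use of towers and gaps in that step is indebted to
\cite{AB,BC,Mo}. As in \cite{PPT}, hyperbolicity is finally
obtained by applying a theorem of Sacker and Sell to the adjoint
cocycle.

\section{Preliminaries}

Let $M$ be a smooth closed Riemannian manifold. The space
$\Diff^1(M)$ carries the $C^1$ topology, and ``generic'' means
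belonging to a residual set.

\begin{defin}
A sequence $y_k$ is a \emph{$d$-pseudo-orbit} of $f$ if
$\dist(y_{k+1},f(y_k))\le d$ for all $k$. The diffeomorphism $f$ has
the \emph{shadowing property} if for every $\ep>0$ there is $d>0$
such that each $d$-pseudo-orbit stays within $\ep$ of an orbit. It
has the \emph{Lipschitz periodic shadowing property} if there is $L$
such that, for small $d$, each periodic $d$-pseudo-orbit stays within
$Ld$ of a periodic orbit.
\end{defin}

\begin{defin}
We call $f$ \emph{hyperbolic} if its chain recurrent set is
hyperbolic. This open condition is equivalent to Axiom A with no
cycles, and to $\Omega$-stability.
\end{defin}

\begin{defin}
The \emph{index} of a hyperbolic periodic orbit $O$ is
$\dim W^s(O)$. A \emph{homoclinic tangency} is a nontransverse
intersection of $W^s(O)$ and $W^u(O)$. Two such orbits of different
indices form a \emph{heterodimensional cycle} if the unstable
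manifold of each meets the stable manifold of the other. The
difference of the indices is the \emph{co-index}. Let $\cU$ be the
open set of diffeomorphisms that are not limits of diffeomorphisms
with a homoclinic tangency or a heterodimensional cycle.
\end{defin}

We prove the following two theorems.

\begin{thm}\label{t1}
The hyperbolic diffeomorphisms are dense in $\cU$. Thus every
diffeomorphism of $M$ is a $C^1$ limit of diffeomorphisms that are
hyperbolic, have a homoclinic tangency, or have a heterodimensional
cycle.
\end{thm}

\begin{thm}\label{t2}
{\rm(a)} The Lipschitz periodic shadowing property holds on an open
and dense subset of $\cU$.

{\rm(b)} A generic diffeomorphism with the shadowing property is
$\Omega$-stable, unless it is a limit of diffeomorphisms with a
homoclinic tangency or with a cycle of co-index greater than one.
\end{thm}

\begin{proof}[Proof of Theorem \ref{t2}]
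Part (a) follows from Theorem \ref{t1} and \cite{OPT}. By \cite{BD},
a generic limit of cycles of co-index one has a robust cycle. It
therefore has periodic orbits $O,O'$ in one chain recurrence class
with $\dim W^u(O)+\dim W^s(O')<\dim M$. Shadowing would give a point
of $W^u(O)\cap W^s(O')$, contrary to the Kupka--Smale theorem. So a
generic diffeomorphism with shadowing, outside the stated exceptions,
lies in $\cU$, and Theorem \ref{t1} applies.
\end{proof}

Four known results will be used, and we record them as lemmas. A
\emph{class} is a chain recurrence class. An invariant bundle over a
compact invariant set is \emph{thin trapped} if there are continuous
families of $C^1$ discs $\mathcal W(x)\ni x$ (\emph{plaques}),
tangent to it at $x$ and of arbitrarily small diameter, with
$f(\overline{\mathcal W(x)})\subset\mathcal W(f(x))$. The families
can be taken nested.

\begin{lem}[\cite{BC,Cr,CP}]\label{structure}
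For generic $f\in\cU$ the following hold.
\begin{itemize}
\item[\rm(a)] All periodic orbits are hyperbolic. A class either has
no periodic points (is \emph{aperiodic}), or is a homoclinic class
whose periodic orbits all have the same index.
\item[\rm(b)] A homoclinic class $H=H(O)$ has a dominated splitting
$E^{cs}\oplus E^{cu}$, where $\dim E^{cs}$ is the index of $O$. The
bundles are thin trapped by $f$ and $f^{-1}$, respectively.
\item[\rm(c)] If $E^{cs}$ is not uniformly contracted, it has a
dominated splitting $E^s\oplus E^c$ with $E^s$ uniformly contracted
and $\dim E^c=1$. There are periodic orbits homoclinically related to
$O$ with exponent along $E^c$ arbitrarily close to $0$. Moreover, two
distinct points of $H$ lie on one strong stable leaf.
\item[\rm(d)] An aperiodic class has a partially hyperbolic splitting
$E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$. The bundle $E^c$ is thin
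trapped, and its exponent is zero for every invariant measure.
\end{itemize}
\end{lem}

Most of this is Addenda A and B of \cite{Cr}. For the last assertion
of (c), if there are no such points then $H$ lies in a locally
invariant submanifold tangent to $E^c\oplus E^{cu}$ \cite{BC2}. The
theorem on extremal bundles \cite[Section 2]{CP} then makes $E^c$
uniformly contracted.

The next lemma is Hayashi's connecting lemma \cite{Ha}, in the form
given by the perturbation boxes of \cite[Section 2]{BC}.

\begin{lem}\label{connect}
Every $f$ has arbitrarily small open neighborhoods $\cV$ for which
there are $N_0$ and $\rho>1$ with the following property. Let
$B_1,\dots,B_k$ be small balls such that the sets $f^j(B_i)$,
$0\le j\le N_0$, are pairwise disjoint, and call their union the
\emph{tube}. Let $g_0\in\cV$ equal $f$ on the tube. Take a finite
pseudo-orbit of $g_0$ with ends outside the tube, each of whose jumps
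joins two points of a concentric ball $\rho^{-1}B_i$. Then some
$g\in\cV$, equal to $g_0$ off the tube, has an orbit segment with the
same ends. This segment lies in the union of the tube and the
pseudo-orbit.
\end{lem}

\begin{lem}\label{strong}
Let $f\in\cU$, and let $K$ be a compact invariant set with a
dominated splitting $E\oplus E^c\oplus F$, $\dim E^c=1$. There are
$\delta>0$ and neighborhoods $\cV$ of $f$ and $V$ of $K$ with the
following property. If $g\in\cV$ has a periodic orbit $O\subset V$
with central exponent in $[-\delta,\delta]$, then the strong stable
and strong unstable manifolds of $O$, tangent to the continuations of
$E$ and $F$, meet only in $O$.
\end{lem}

This goes back to \cite{Pu}; see also \cite{Cr,CP}. By \cite{Go2}, a
perturbation of size $O(\delta)$ makes the central multiplier $\pm1$
and keeps such an intersection. A cycle can then be created
\cite{BD}.

\begin{lem}[{\cite[Section 3]{BC}, \cite[Section 6]{Gu}}]
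\label{marker}
Let $K$ be a compact invariant set without periodic points. For every
$n$ there is an open set $U$ such that the sets $f^j(\overline U)$,
$0\le j<n$, are disjoint, and every point of $K$ enters $U$ within
$(2\dim M+2)n$ steps.
\end{lem}

From now on $f\in\cU$ is generic. In Sec.~\ref{s3} we show that its
homoclinic classes are hyperbolic. In Sec.~\ref{s4} we deduce that
$f$ is a limit of hyperbolic diffeomorphisms, which proves
Theorem~\ref{t1}.

\section{Hyperbolicity of the homoclinic classes}\label{s3}

Suppose that a homoclinic class $H$ is not hyperbolic. Replacing $f$
by $f^{-1}$ if necessary, we are in case (c) of Lemma
\ref{structure}. Take $\delta,\cV,V$ from Lemma \ref{strong} for $H$,
with $\cV$ as in Lemma \ref{connect} and with $\cV,V$ so small that
the cone fields of the splitting persist. Choose $O$ with $H=H(O)$
and central exponent in $(-\delta/2,0)$. Our perturbations equal $f$
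near $O$. We shall contradict the following lemma.

\begin{lem}\label{horseshoe}
No $g\in\cV$ has a transitive, locally maximal hyperbolic set
$\Lambda$ with $O\subset\Lambda\subset V$, and points $x\in\Lambda$,
$y\notin\Lambda$ with $y\in W^{ss}(x)\cap W^u(O)$.
\end{lem}

\begin{proof}
Take periodic orbits $O_n\subset\Lambda$ that pass ever closer to $x$
and spend a fraction of time tending to $1$ near $O$. Their central
exponents eventually exceed $-\delta$. Both $W^{ss}(O_n)$ and
$W^u(O_n)$ contain points tending to $y$, whose forward, respectively
backward, iterates avoid a fixed small ball around $y$ disjoint from
$\Lambda$. For large $n$, an arbitrarily small perturbation in that
ball joins these points. This contradicts Lemma \ref{strong}.
\end{proof}

\subsection{Plaques and ages}

We use on $T_HM$ the maximum of adapted norms \cite{Go1} on the three
bundles. With $d(z)=\|Df|_{E^c(z)}\|$ and some $\gamma>0$,
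$$
\|Df|_{E^s(z)}\|\le\min(e^{-\gamma},e^{-5\gamma}d(z)),\qquad
\|(Df|_{E^{cu}(z)})^{-1}\|\le e^{-5\gamma}/d(z).
$$
We write $z_j=f^j(z)$, and $y-z=\exp_z^{-1}(y)$ for nearby points.
Along an orbit in $H$ put
$$
\Phi(k,n)=e^{2\gamma(n-k)}\prod_{j=k}^{n-1}d(z_j).
$$
Let two orbit segments, indexed by $k\le j\le n$, stay close to
$(z_j)$, and let $\xi_j$ be their difference. Invariance of cones
gives
\begin{align}
|\xi_j|&\le Ce^{-\gamma(j-k)}\Phi(k,j)\,|\xi_k|
&&\text{if $\xi_n$ is in the cone of $E^{cs}$},\label{forward}\\
|\xi_j|&\le Ce^{-2\gamma(n-j)}\Phi(j,n)^{-1}|\xi_n|
&&\text{if $\xi_k$ is in the cone of $E^{cu}$}.\label{backward}
\end{align}

Let $W^s_{loc}(O)$ and $W^u_{loc}(O)$ consist of the points whose
forward, respectively backward, orbits stay in a fixed small
neighborhood of $O$. Fix trapped plaques $\Wcs(z),\Wcu(z)$ that are
much smaller than this neighborhood, and so small that
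(\ref{forward}) and (\ref{backward}) hold within ten plaque diameters
of an orbit in $H$.

The set $\cH=H\cap W^s(O)\cap W^u(O)$ is dense in $H$. The plaques of
its points are open pieces of $W^s(O)$ and $W^u(O)$. In particular,
two plaques of the same kind agree near a common point. For
$z,z'\in\cH$, the point
$$
[z,z']=\Wcu(z)\cap\Wcs(z'),
$$
which exists if $z,z'$ are close, is a transverse homoclinic point
and belongs to $\cH$. Trapping will be used in two ways, for both
kinds of plaques. A point of $\Wcs(z)$ close to $z$ has its whole
forward orbit close to that of $z$. A point of $f(\Wcs(z))$ can be
moved a uniform distance along $W^s(O)$ without leaving $\Wcs(f(z))$.

For $z\in W^u(O)$, let $\alpha(z)$ be the least $n\ge0$ with
$z_{-n}\in W^u_{loc}(O)$. For $z\in W^s(O)$, let $\beta(z)$ be the
least $n\ge0$ with $z_n\in W^s_{loc}(O)$. There is $n_0$ such that,
for $z\in\cH$, the age $\alpha$ varies by at most $n_0$ on $\Wcu(z)$
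and $\beta$ varies by at most $n_0$ on $\Wcs(z)$.

\subsection{Good pairs}

\begin{lem}\label{periodic}
If $q\in H$ is periodic, then $W^{ss}(q)\cap H=\{q\}$.
\end{lem}

\begin{proof}
Let $y\ne q$ belong to this intersection. The point $q$ has the index
of $O$, and intersecting its invariant manifolds with the plaques of
nearby points of $\cH$ shows that it is homoclinically related to
$O$. Choose a horseshoe $\Lambda\subset H$ that contains $q$ and $O$
but not $y$. The nonperiodic point $y$ is accumulated by $W^u(O)$.
Apply Lemma \ref{connect} to a tiny ball around $y$. This puts a
forward iterate of $y$ on $W^u(O)$ without changing its future or
$\Lambda$, contrary to Lemma \ref{horseshoe}.
\end{proof}

Let $C_0\ge1$ bound $\|Df^{\pm1}\|$, and put $\mu=1/(8C_0^2)$. We
shall choose large constants $K_1$, $K_2=100K_1$, $K_3$, $L$, $T$ in
this order, and finally a small $\ell_0$.

\begin{defin}
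Points $a\in\cH$ and $b\in\cH\cap\Wcs(a)$ form a \emph{good pair} if
$\ell=|b-a|\in(0,\ell_0]$ and the $E^c$ component of $b-a$ has norm
at most $\ell/L$.
\end{defin}

Good pairs exist for all $L$ and $\ell_0$. To get one, iterate two
points of $H$ on one strong stable leaf, approximate them by points
of $\cH$, and take a bracket.

\begin{lem}\label{return}
If $T$ is large and $\ell_0$ is small, the following holds for every
good pair. Let $B$ be the ball of radius $L\ell$ around $a$. The sets
$f^j(B)$, $|j|\le T$, are disjoint. If $z,z_n\in B$ with $n\ge1$, and
$m_0=2n_0+3$, then
$$
\alpha(z)\le\alpha(z_n)-m_0\ \text{ if }z\in W^u(O),\qquad
\beta(z_n)\le\beta(z)-m_0\ \text{ if }z\in W^s(O).
$$
\end{lem}

\begin{proof}
Suppose that the ball of radius $100L\ell$ meets one of its first
$2T$ iterates, for good pairs with $\ell\to0$. Along a subsequence,
$a$ tends to a periodic point $q\in H$. Since $q$ is hyperbolic,
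$|a-q|=O(\ell)$. One of $a-q$, $b-q$ has an $E^s$ component of norm
at least $\ell/3$, and so lies in a fixed cone around $E^s$. Iterate
this point backward until it is at a fixed small distance from the
orbit of $q$. In the limit we get a point that Lemma \ref{periodic}
excludes.

So $n>T$, and the distance from $B$ to $O$ is much greater than the
diameter of $B$. The first inequality is now clear if
$\alpha(z_n)\ge m_0$. Otherwise $z_n$ lies in a fixed compact part of
$W^u(O)$, so that $\dist(z,O)\le\frac12\dist(z_n,O)$ for large $T$.
This is impossible for two points of $B$. The second inequality is
proved in the same way.
\end{proof}

Fix a good pair \emph{for which $\alpha(a)+\alpha(b)$ is minimal},
and put $\theta=\ell/L$. Use on $B$ the coordinates $(s,t,u)$ given
by the components of $z-a$ in $E^s\oplus E^c\oplus E^{cu}$. Up to
errors $o(\ell)$ as $\ell\to0$, the plaques in $B$ are the planes
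$u=\mathrm{const}$ and $(s,t)=\mathrm{const}$, and the maps $f^j$,
$|j|\le T$, are linear. We call a quantity \emph{negligible} if it is
at most $C'\ell e^{-\gamma T/2}+o(\ell)$ with $C'$ independent of $T$
and $\ell$. Such a quantity is as small a fraction of $\theta$ as we
wish. Constants denoted by $C$ are also independent of $L$.

Let $Z$ be the set of points of $\cH\cap\Wcs(a)$ with $|t|\le2\theta$
whose $s$-coordinate is within $20K_1\theta$ of $s(a)$ or $s(b)$.
Choose $v\in Z$ \emph{with minimal $\alpha$}. Let $c$ be that one of
$a,b$ whose $s$-coordinate is far from $s(v)$. Put $\Sigma=\Wcu(v)$,
and let $I$ be the segment between $t(c)$ and $t(v)$. For
$0\le i\le10$ define
\begin{align*}
S_i&=\{(s,t):\ |s-s(c)|\le iK_1\theta,\
\dist(t,I)\le i\mu\theta/10\},\\
P_i(u_0)&=S_i\times\{|u-u_0|\le iK_1\theta\}.
\end{align*}
Our aim is to move the sheet of $W^u(O)$ through $c$ to the level
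$t(v)$. The next lemma says that this does not disturb the past of
$\Sigma$.

\begin{lem}\label{past}
No point of $\Sigma\cap B$ has a backward iterate in $B$ with
$(s,t)\in S_{10}$.
\end{lem}

\begin{proof}
Suppose that $w=f^{-n}(y)$ is such an iterate. The point
$w'=[v_{-n},a]\in\cH$ has the same coordinates $(s,t)$ as $w$, up to
$o(\ell)$. By Lemma \ref{return},
$$
\alpha(w')\le\alpha(y)-m_0+n_0\le\alpha(v)-3.
$$
So $w'\notin Z$, which means that $|t(w')|>2\theta$. Since
$|t(c)|\le\theta$ and $|t(v)|\le2\theta$, this forces
$|t(w')-t(v)|\le2\mu\theta$.

For large $L$, the distance between $f(v)$ and $f(w')$ lies in
$[\ell/(2C_0),\ell]$. The central component of their difference has
norm at most $3C_0\mu\theta$. By the choice of $\mu$, they form a
good pair. The sum of their ages is at most
$2\alpha(v)-1<\alpha(a)+\alpha(b)$, a contradiction.
\end{proof}

\subsection{Creating a strong connection}

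\begin{lem}\label{close}
Let $g_0\in\cV$ equal $f$ outside $\bigcup_{j=1}^{T}f^{-j}(B)$, and
let $0\le i\le5$. The following two points cannot both exist:
\begin{itemize}
\item a homoclinic point $x\in\Sigma$ of $O$ for $g_0$, with
$|u(x)|\le\ell$, whose $g_0$-orbit stays in $V$ and avoids
$P_{i+2}(u(x))$;
\item a point $c'$ of the unstable manifold of $O$ for $g_0$, at a
negligible distance from $S_i\times\{u(x)\}$.
\end{itemize}
\end{lem}

\begin{proof}
The homoclinic orbit of $x$ is transverse, because it stays in $V$.
Since $g_0=f$ on $f^j(B)$ for $0\le j\le T$, the strong stable
manifold of $x$ for $g_0$ contains a point $y$ with $s(y)=s(c')$ and
with $(t,u)$ negligibly close to $(t(v),u(x))$. Up to a negligible
error, $y-c'$ is a vector along the $t$-axis of length at most
$4\theta$.

Divide this segment into $k$ equal parts by points
$y^0=c',\dots,y^k=y$. For $0\le m<k$ put $j=m(N_0+1)$, and let $B_m$
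be the ball around $f^j(y^m)$ of radius
$2\rho\dist(f^j(y^m),f^j(y^{m+1}))$. The set $f^{-j}(B_m)$ has size
at most $C\rho\theta/k$ in the $t$-direction. Fix $k$ with
$C\rho/k<\mu/20$. The diameter of this set is at most $K_1\theta/2$,
where $K_1$ depends only on $k,N_0,\rho,C_0$. This is our choice of
$K_1$. All these sets then lie in $P_{i+1}(u(x))$.

The first $N_0$ iterates of the balls are disjoint by Lemma
\ref{return}, and the tube misses the orbit of $x$. The forward
$g_0$-orbit of $y$ never returns to $P_{i+1}(u(x))$. Indeed, a return
takes more than $T$ steps, after which the iterates of $x$ and $y$
are negligibly close.

Apply Lemma \ref{connect} to the pseudo-orbit that comes from near
$O$ along the past of $c'$ and jumps from $f^j(y^m)$ to
$f^j(y^{m+1})$ in each $B_m$. We get $g\in\cV$ for which
$f^{k(N_0+1)}(y)$ lies on $W^u(O)$. The future of this point and the
orbit of $x$ are unchanged. So the point lies on the strong stable
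manifold of an iterate of $x$, and is not on the orbit of $x$. A
small horseshoe around that orbit contradicts Lemma \ref{horseshoe}.
\end{proof}

Taking $g_0=f$, $i=0$, $c'=[c,x]$ and using Lemma \ref{past}, we
obtain:
\begin{equation}\label{allreturn}
\text{each $x\in\cH\cap\Sigma$ with $|u(x)|\le\ell$ has a forward
iterate in $P_2(u(x))$.}
\end{equation}
It remains to deal with these returns. This is delicate when $E^{cu}$
is not uniformly expanded.

\subsection{Returns contract the central direction}

Let $z\in\cH\cap B$ with $|u(z)|\le3K_3\theta$. The cube
$$
Q=\{|s-s(c)|,\ |t|,\ |u-u(z)|\le K_2\theta\}
$$
contains $[c,z]$. Let $w=w(z)$ minimize $\beta$ on $\cH\cap Q$. By
Lemma \ref{return},
\begin{equation}\label{exit}
\text{the forward iterates of points of $\cH\cap\Wcs(w)\cap B$ avoid
$Q$.}
\end{equation}
Applying (\ref{allreturn}) and (\ref{exit}) to $[v,w]$, we see that
\begin{equation}\label{far}
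|u(w)-u(z)|>K_2\theta/2.
\end{equation}
A point of $\cH\cap\Wcs(w)$ outside $B$ can enter $P_3(u(z))$ only
during its first $n_0$ steps. If $\beta(w)>0$, this follows from the
minimality of $\beta(w)$. If $\beta(w)=0$, a later entry point lies
with $w$ on the single sheet of $W^s_{loc}(O)$ that meets $B$,
contrary to (\ref{far}).

\begin{lem}\label{contract}
Let $z\in\cH$ and $n\ge1$. Suppose that
$$
z\in S_9\times\{|u|\le2K_3\theta\},\qquad
z_n\in S_9\times\{|u|\le3K_3\theta\},\qquad \Phi(0,n)>1,
$$
where $\Phi$ is taken along the orbit of $z$. Then
$z_j\in P_4(u(z))$ for some $0<j<n$.
\end{lem}

\begin{proof}
Suppose not. Let $w=w(z)$, and put
$$
z'=f^{-n}([z_n,w]),\qquad x^1=[v,z'],\qquad m_1=n.
$$
By (\ref{backward}), $z'$ is negligibly close to $z$, so $x^1$ is
defined. If $x^i$ has a forward iterate $x^i_j\in P_3(u(z))$, put
$$
m_{i+1}=j,\qquad x^{i+1}=f^{-j}([x^i_j,w]).
$$
By the remarks above, $m_2\le n+n_0$ and $m_{i+1}<m_i$ for $i\ge2$.
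So the process stops. By trapping, the points $x^i_j$ with
$j\le\min(m_i,n)$ lie in the plaques $\Wcu(x^1_j)$, so
(\ref{forward}) and (\ref{backward}) apply with the function $\Phi$
of the orbit of $z$. If $m_2\ge n$, we write $n$ for $m_2$ in the
estimates. This changes only the constants.

We claim that $\Phi(0,m_i)>1$ for all $i$. Suppose that this first
fails for $j=m_{i+1}<n$. Then $\Phi(j,m_h)>1$ for $h\le i$. Apply
(\ref{forward}) to the orbits of $x^1$ and $z'$, and apply
(\ref{backward}) to each of the other modifications. This gives
$$
|x^i_j-z_j|\le C\ell e^{-\gamma j}
+\sum_{h\le i}C\ell e^{-2\gamma(m_h-j)}.
$$
In particular, all the intermediate points at time $j$ lie in $B$.
By Lemma \ref{return}, the numbers $j$ and $m_h-j$ then exceed
$T-n_0$, so the right side is negligible. Hence $z_j\in P_4(u(z))$,
contrary to our assumption. This proves the claim.

By the claim and (\ref{backward}) at time $0$, each $x^i$ lies in
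$\cH\cap\Sigma$ and $u(x^i)$ is negligibly close to $u(z)$. The last
of these points contradicts (\ref{allreturn}).
\end{proof}

Let $(z_j)$ now be the orbit of $c$. Let $n$ be the first time at
which it lies in some $P_4(u_0)$ with $|u_0|\le2K_3\theta$. Such a
time exists, because $c$ lies in one of these sets and its backward
orbit tends to $O$. Lemma \ref{contract} gives
\begin{equation}\label{suffix}
\Phi(k,n)\le1\quad\text{if $k<n$ and
$z_k\in S_9\times\{|u|\le2K_3\theta\}$}.
\end{equation}
This makes the sheet $\Wcu(z_n)$ insensitive to perturbations of its
past, in the following sense. Put
$Y=S_8\times\{|u|\le K_3\theta\}$.

\begin{lem}\label{robust}
Let $\zeta\in\Wcu(z_n)$ with $|u(\zeta)|\le3K_3\theta$. There is a
point $\zeta'\in W^u(O)$, negligibly close to $\zeta$, whose backward
iterates avoid $Y$.
\end{lem}

\begin{proof}
We construct orbits $y^i$ and $z^i$, with $z^i_j\in\cH\cap\Wcs(z_j)$
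and $y^i_j\in\Wcu(z^i_j)$ for $k_i\le j\le n$. Start with $z^0=z$,
$y^0_n=\zeta$ and $k_0=-\infty$. If $y^i_k\in Y$ for some $k<n$, put
$k_{i+1}=k$ and $z^{i+1}_k=[v,z^i_k]$. Let $y^{i+1}_n$ be the point
of $\Wcu(z^{i+1}_n)$ with the same $u$-coordinate as $\zeta$. We
check by induction that this is well defined, that
$\Phi(k_i,n)\le1$, that $y^i_{k_i}\in\Sigma\cap B$, and that
\begin{equation}\label{step}
|y^{i}_j-y^{i-1}_j|\le C\ell e^{-\gamma(j-k_i)}\Phi(k_i,j),
\qquad k_i\le j\le n.
\end{equation}

Let $k=k_{i+1}$. Lemma \ref{past} gives $k>k_i$, and Lemma
\ref{return} gives $k-k_i>T$ and $n-k>T$. If $\Phi(k,n)>1$, then
$\Phi(k_h,k)<1$ for $1\le h\le i$. By (\ref{backward}) and
(\ref{step}),
$$
|y^i_k-z_k|\le C\ell e^{-2\gamma(n-k)}
+\sum_{1\le h\le i}C\ell e^{-\gamma(k-k_h)}.
$$
This is negligible, contrary to (\ref{suffix}). So $\Phi(k,n)\le1$.

By trapping, $z^i_k$ is close to $y^i_k$. Hence $z^{i+1}_k$ is
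defined and lies in $\Wcs(z_k)$, and its distance from $z^i_k$ is at
most $C(\ell+|y^i_k-z^i_k|)$. Now (\ref{forward}) and
(\ref{backward}) give
$$
|z^{i+1}_n-z^i_n|\le C\ell e^{-\gamma(n-k)}.
$$
The sum of these bounds is negligible, so $y^{i+1}_n$ is defined.

The difference $y^{i+1}_j-y^i_j$ lies in the cone of $E^{cs}$ at time
$n$, and hence also at time $k$. At that time $y^{i+1}_k$ lies on
$\Sigma$, which passes within $C\ell$ of $y^i_k$. So the difference
has norm at most $C\ell$, and $y^{i+1}_k\in B$. Then (\ref{forward})
gives (\ref{step}) for $i+1$.

The times $k_i$ increase, so the process stops. By (\ref{step}), the
last point $y^i_n$ is the required $\zeta'$.
\end{proof}

\subsection{End of the proof}

We first divert the future of $v$. By (\ref{allreturn}), $v$ has a
first forward iterate $e$ in $P_7(u(v))$. Put $e'=[e,w(v)]$. By
(\ref{exit}) and (\ref{far}), neither $e'$ nor its forward iterates
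lie in $P_7(u(v))$.

Up to $o(\ell)$, the vector $e'-e$ lies in $E^{cu}$ and has norm at
most $2K_2\theta$. For $J>N_0$, let $B_*$ be the ball around
$f^{-J}(e)$ of radius $2\rho\dist(f^{-J}(e),f^{-J}(e'))$. By
domination, $f^J(B_*)$ has size at most
$C\rho K_2\theta e^{-5\gamma J}$ in the directions $s$ and $t$. Fix
$J$ so that this is less than $\mu\theta/20$. The diameter of
$f^J(B_*)$ is at most $K_3\theta/2$, where $K_3\ge K_2$ depends only
on $J,K_2,\rho,C_0$. This is our choice of $K_3$, and it gives
$f^J(B_*)\subset Y$.

Apply Lemma \ref{connect} to the pseudo-orbit that follows $v$, jumps
from $f^{-J}(e)$ to $f^{-J}(e')$, and then goes to $O$. By Lemma
\ref{past}, the past of $v$ misses the tube. We get $g_0\in\cV$ for
which $v$ is a homoclinic point. Its $g_0$-orbit stays in $V$ and
avoids $P_7(u(v))$.

On $B$, the map $\Psi=g_0^J\circ f^{-J}$ is the identity outside
$f^J(B_*)$, and its Lipschitz constant is bounded independently of
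$T$ and $\ell$. It fixes the boundary of the disc
$\Wcu(z_n)\cap\{|u|\le3K_3\theta\}$. By a degree argument, this disc
contains a point $\zeta$ with $u(\Psi(\zeta))=u(v)$. Moreover,
$\Psi(\zeta)$ has $(s,t)\in S_5$.

Take $\zeta'$ from Lemma \ref{robust}. Its past meets the tube at
most during the last $J$ steps, so $c'=\Psi(\zeta')$ lies on the
unstable manifold of $O$ for $g_0$. The points $x=v$ and $c'$
contradict Lemma \ref{close} with $i=5$. Thus every homoclinic class
of $f$ is hyperbolic.

\section{Removing the aperiodic classes}\label{s4}

The auxiliary notation of Sec.~\ref{s3} is now released. A hyperbolic
class is isolated in the chain recurrent set. Hence the union $\cA$
of the aperiodic classes is compact, and each neighborhood of $\cA$
contains all but finitely many classes. If $\cA$ is empty, then $f$
is hyperbolic, so assume that it is not.

By Lemma \ref{structure}(d) and compactness, $\cA$ has a partially
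hyperbolic splitting $E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$. The
other two dimensions are locally constant. We use an adapted metric.
Since all central exponents vanish,
\begin{equation}\label{neutral}
\tfrac1n\log\|Df^n|_{E^c}\|\to0\quad\text{uniformly on }\cA.
\end{equation}

\subsection{Entropy}

\begin{lem}\label{entropy}
The topological entropy of $f$ on $\cA$ is zero.
\end{lem}

\begin{proof}
Otherwise, by the variational principle, some aperiodic class $K$ has
entropy $h>0$. Around each $x\in K$ form a box, the product of a
small trapped central plaque with much smaller balls in $E^s$ and
$E^u$. If $x'$ is close to $f(x)$, then $f$ stretches the box of $x$
across that of $x'$ in the $E^u$ direction and maps it inside in the
other two. By Brouwer's theorem, periodic pseudo-orbits in $K$ with
small enough jumps are shadowed, to any prescribed accuracy, by
periodic orbits of the same period.

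Close up separated orbit segments of $K$ by pseudo-orbits of bounded
length. We obtain $\ep>0$ such that, for any neighborhood of $K$ and
infinitely many $n$, there are $e^{hn/2}$ points of period $n$ that
are $(n,\ep)$-separated and have orbits in this neighborhood. Put
$\sigma=h/(4\dim M)$. Some ball of radius $e^{-\sigma n}$ contains at
least $e^{hn/5}$ of these points. Let $q$ be one of them.

Another one, $q'$, has an iterate $z=f^j(q')$, $0<j<n$, at distance
more than $e^{-\sigma n/4}$ from the orbit of $q$. Indeed, an orbit
that stays within this distance $\ep/3$-follows pieces of the orbit
of $q$ on a bounded number of time intervals, each of length
proportional to $n$. The number of separated orbits of this kind is
at most polynomial in $n$.

By (\ref{neutral}) we can take the neighborhood so small that, in at
most $n$ steps forward or backward, central vectors grow by at most
$Ce^{\sigma n/4}$. The local manifolds $W^{uu}(q)$ and $W^{ss}(q)$
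pass within $2e^{-\sigma n}$ of $q'$. Iterating them along the orbit
of $q'$, we see that $f^j(W^{uu}(q))$ and $f^{j-n}(W^{ss}(q))$ pass
within $e^{-\sigma n/2}$ of $z$. Apply Lemma \ref{connect} to the
ball of radius $2\rho e^{-\sigma n/2}$ around $z$. Its first $N_0$
iterates are disjoint since $K$ is aperiodic, and they miss the orbit
of $q$. The strong manifolds of that orbit now intersect, contrary to
Lemma \ref{strong}.
\end{proof}

\subsection{Towers and clusters}

Fix a small $\eta>0$. We shall construct a hyperbolic $g$ at $C^1$
distance $O(\eta)$ from $f$.

There is $k_0$, depending only on $M$, such that for small $R$ the
manifold is covered by $k_0$ families of $R$-balls, with centers
$10R$ apart within each family. For a large $N$, apply Lemma
\ref{marker} to $\cA$ with $n=k_0(N+2)$. We get an open set $U_*$ and
a compact set $D_*\subset U_*$ such that every point of $\cA$ enters
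the interior of $D_*$ within $T/2$ steps. Here $T=k_1N\ge2k_0(N+2)$,
and $k_1$ depends only on $M$. We choose $\nu>0$ small in terms of
$f$, then $\omega>0$ small in terms of $\nu$ and $\eta/k_1$, and then
$N$.

Split the chain recurrent set of $f$ into two disjoint compact
invariant sets, one very close to $\cA$ and the other a finite union
of hyperbolic classes. Let $V,V'$ be small neighborhoods of them, and
let $f_1$ be a $C^2$ diffeomorphism very $C^1$-close to $f$. If $g$
is $C^0$-close to $f_1$ and equals it on $V'$, then every class of
$g$ lies in $V$ or in $V'$, and those in $V'$ are hyperbolic.

The last parameter is $R\to0$. Let $X$ be the set of points on
bi-infinite $R^{1+4\nu}$-pseudo-orbits of $f_1$ in $\overline V$.
Along each such pseudo-orbit the derivative, read in exponential
charts, has a partially hyperbolic splitting. With suitable $V$ and
$f_1$, these pseudo-orbits have the following properties.
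\begin{itemize}
\item[(i)] Central multipliers over at most $2T$ steps lie in
$[e^{-\omega T},e^{\omega T}]$. Over $n$ steps, forward or backward,
they are at most $Ce^{\omega n}$.
\item[(ii)] There are at most $Ce^{\omega n}$ segments that are
$(n,\ep_0)$-separated. Here $\ep_0$ is a fixed scale, depending only
on $f$, below which the cone estimates hold.
\item[(iii)] Splittings at points $O(R)$ apart differ by
$O(R^\kappa)$, where $\kappa\in(0,1]$ depends only on $f$. We take
$\nu<\kappa/5$.
\end{itemize}
Properties (i) and (ii) follow from (\ref{neutral}) and Lemma
\ref{entropy} by cutting pseudo-orbits into blocks of a fixed large
length. Property (iii) is the usual H\"older estimate. The two
pseudo-orbits stay $R^{1/2}$-close for a time proportional to
$\log(1/R)$ in both directions, and this determines the splitting up
to a power of $R$.

Take the balls of the cover that meet $D_*$. For a ball in the $m$th
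family, $0\le m<k_0$, apply $f_1^{m(N+2)}$ to the concentric balls of
radii $2R$ and $3R$. Keeping only images that meet $X$, we get sets
$D_i\subset U_i$ of diameter $O(R)$. The sets $f_1^j(U_i)$,
$0\le j\le N+1$, are at mutual distances at least $cR$, and
$\dist(D_i,\partial U_i)\ge cR$, with $c>0$ independent of $R$. Each
of our pseudo-orbits visits $D=\bigcup D_i$ in every time interval of
length $T$. On $U_i$ use linear coordinates $(s,t,u)$ given by the
splitting at a point of $X\cap U_i$. We call $(s,u)$ the
\emph{lateral} coordinates.

\begin{lem}\label{count}
The lateral projection of $X\cap U_i$ is covered by $R^{-\nu}$ balls
of radius $R^{1+3\nu}$.
\end{lem}

\begin{proof}
Suppose that the $u$-coordinates of two points of $X\cap U_i$ differ
by at least $R^{1+3\nu}/2$. Let $\lambda^{-1}>1$ be a lower bound for
the expansion in $E^u$, and take the least $j$ with
$\lambda^{-j}\ge R^{-4\nu}$. For $j$ steps, linearize along the
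pseudo-orbit that defines the coordinates. For small $\nu$, both the
jumps and the quadratic terms are $O(R^{1+4\nu})$. Pulled back to
time $0$, their $E^u$ components have sum $o(R^{1+3\nu})$.

So at time $j$ the difference of the two pseudo-orbits has an $E^u$
component of norm at least $R^{1-\nu}/4$. By (i), its other
components are $O(R^{1-\nu/2})$. The difference therefore lies in the
unstable cone and is much larger than the jumps. It reaches size
$\ep_0$ by time $C_1\log(1/R)$, where $C_1$ depends only on $f$. The
same holds backward in time for the $s$-coordinates. By (ii), a set
of points with lateral distances at least $R^{1+3\nu}$ has at most
$CR^{-2C_1\omega}\le R^{-\nu}$ elements.
\end{proof}

Enlarge these balls to radius $R^{1+2\nu}$, and call the connected
components of their union \emph{clusters}. A cluster $\Gamma$ has
diameter at most $2R^{1+\nu}$. It supports a smooth function
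$\chi_\Gamma(s,u)\in[0,1]$, with gradient $O(R^{-1-2\nu})$, that
equals $1$ near the projected points of $X$ in $\Gamma$.

\subsection{The perturbation}

Put $r=R^{1+5\nu}$, $A=\eta N$ and $\ep=e^{-A/4}$. Call an interval
$[kr,(k+1)r]$ of the $t$-axis \emph{active} for $\Gamma$ if its
product with $\Gamma$ comes within $2r$ of $D_i$. Let
$$
y_\Gamma(t)=\frac r{2\pi}\sin\frac{2\pi t}r
$$
on the active intervals, and $y_\Gamma=0$ elsewhere. Smooth the
corners at the ends of the active set, inside this set and in zones
of length much less than $\ep r$, keeping $0\le y_\Gamma'\le2$ there.
Let $\psi$ be the time-$\eta$ map of the field
$\sum_\Gamma\chi_\Gamma y_\Gamma\,\partial_t$ on $U=\bigcup U_i$.

Let $\xi$ be the following small shift of $t$. On an active interval
of $\Gamma$ it adds $\sigma r\chi_\Gamma\,b(t/r)$. Here $b$ is a
fixed $1$-periodic bump function that equals $1$ on $[0.4,0.6]$ and
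vanishes on $[-0.25,0.25]$. The number $\sigma\in[0,\eta/100]$
depends on the cluster and the interval, and is chosen below. Define
$$
g=f_1^{j+1}\psi f_1^{-j}\ \text{ on }f_1^j(U),\ 0\le j<N,\qquad
g=f_1^{N+1}\xi f_1^{-N}\ \text{ on }f_1^N(U),
$$
and $g=f_1$ elsewhere. Then $g^{N+1}=f_1^{N+1}\xi\psi^N$ on $U$.

The lateral derivatives of the displacements are $O(R^{3\nu})$.
Hence $Df_1^{-1}Dg$ is, up to $o(1)$, the identity on $E^s\oplus E^u$
and a factor $1+O(\eta)$ on $E^c$. So $g$ is $O(\eta)$-close to $f$
in $C^1$ and $O(r)$-close to $f_1$ in $C^0$. Its maximal invariant
set $\Lambda$ in $\overline V$ lies in $X$ and is partially
hyperbolic. Up to a factor $1+o(1)$ per step, the central multiplier
of $g$ along an orbit in $\Lambda$ is the product of that of $f_1$
and the derivatives $\partial_t(\xi\psi^N)$ at the passages through
$U$. At these passages $\chi_\Gamma=1$.

Call a passage \emph{captured} if it lies in an active interval and
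$\psi^N$ brings it within $\ep r$ of the midpoint. The flow of the
sine field multiplies $w=\tan(\pi t/r)$ by $e^A$ in time $A$, and its
derivative is
$$
e^A\,\frac{1+w^2}{1+e^{2A}w^2}.
$$
This gives the following two facts.
\begin{itemize}
\item[(A)] Let $\dist(t/r,\ZZ)\ge\ep$. If the interval is not active,
the passage is unperturbed. If it is active, the passage is captured
and $\partial_t(\xi\psi^N)\le4e^{-A/2}$.
\item[(B)] An uncaptured passage has $\partial_t(\xi\psi^N)\ge1/2$.
If it lies in $D$, then $\partial_t(\xi\psi^N)\ge e^{A/2}/4$.
\end{itemize}
Only the smoothing zones need a comment, and they do not meet $D$. If
an orbit of the flow starts there and stays within $r/4$ of the end
of its interval, it sees only $y_\Gamma'\ge0$. Otherwise its
derivative is $y_\Gamma(\text{end})/y_\Gamma(\text{start})$, which is
at least $1$ if the passage is not captured.

We now choose the shifts so that capture is permanent. Fix a cluster
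and an active interval with midpoint $t_*$. For $N<n\le2T$, the image
of their product under $f_1^n$ has diameter $o(R)$, and so meets at
most one $U_j$. If it meets one, then by (i) and (iii) the
$t$-coordinate of the image in $U_j$ is
$$
b_nr+a_n(t-t_*)+o(r),\qquad
e^{-\omega T}\le|a_n|\le e^{\omega T}.
$$
Indeed, the dependence on the lateral coordinates is
$O(R^{1+\nu+\kappa})=o(r)$. Choose $\sigma$ so that
$$
\dist(b_n+a_n\sigma,\ZZ)>3\ep e^{\omega T}
$$
for all these $n$. This is possible because the excluded values have
total measure at most $40T\ep e^{2\omega T}$. This is less than
$\eta/100$ for large $N$, since $\omega T\le A/16$.

After a captured passage, $\xi\psi^N$ leaves the point within $\ep r$
of $t_*+\sigma r$. So its later passages satisfy
$\dist(t/r,\ZZ)\ge\ep$, up to and including the next one in an active
interval. That passage occurs before time $2T$, since the orbit
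visits $D$. By (A), it is captured in turn.

\subsection{Hyperbolicity of the perturbed map}

Consider an orbit in $\Lambda$. Between consecutive visits to $D$
there are at most $T$ steps and at most $k_1$ passages through $U$.
If no passage is captured, then by (i) and (B) the central multiplier
of each such stretch is at least
$$
2^{-k_1-3}e^{A/2-\omega T}>2.
$$
If some passage is captured, then by (A) each later stretch has
central multiplier at most $8e^{-A/2+\omega T}<1/2$.

Thus along every orbit in $\Lambda$, central vectors tend to zero in
at least one direction of time. Equivalently, no orbit of a nonzero
vector under the adjoint of the central cocycle is bounded in either
that direction or, therefore, on all of $\ZZ$. By the theorem of
Sacker and Sell \cite{SS}, a linear cocycle over a compact chain
transitive set with no nontrivial bounded orbits is hyperbolic. So on
each class of $g$ in $V$, the central bundle is uniformly contracted
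or uniformly expanded.

All classes of $g$ are therefore hyperbolic. They are isolated, hence
finite in number, and $g$ is hyperbolic. Since $\eta$ is arbitrary
and generic diffeomorphisms are dense in $\cU$, Theorem \ref{t1} is
proved. \qed

\end{document}
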